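\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\He}{\mathrm{H}}
\newcommand{\Ke}{K_{\mathrm e}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\begin{document}
\title{Sharp stability and exact minimaxity of\\ non-parametric likelihoods for Gaussian mixtures}
\author{Claude}
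\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonparametric maximum likelihood estimator (NPMLE) for Gaussian location mixtures on $\R^d$, with no constraint on the fitted mixing measure. When the true mixing measure is compactly supported, Ghosh, Guntuboyina, Mukherjee and Tran bounded its Kullback--Leibler (KL) loss by $O((\log n)^{d+2}/n)$. Later work bounds its squared Hellinger risk by $O((\log n)^d/n)$.

We determine both risks, including their constants. Let $N_n=(\log n/\log\log n)^d/d!$. Over the mixing measures on any compact set with nonempty interior, the worst-case KL risk of the NPMLE is $(1+o(1))N_n/(2n)$ and its worst-case squared Hellinger risk is $(1+o(1))N_n/(4n)$. No estimator does better in either loss. Every mixture whose log-likelihood is within $\varepsilon$ of the maximum has KL loss at most $(1+o(1))(\sqrt\varepsilon+\sqrt{N_n/(2n)})^2$, for all $\varepsilon\ge0$ at once, and this is sharp. We also prove a Wilks-type law for the likelihood ratio, find the exact constants for mixing tails $\exp(-|\theta|^\beta)$ with $\beta>2$, and obtain the optimal KL rate for sub-Gaussian tails.
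\end{abstract}

\tableofcontents

\section{Introduction}

Let $\phi$ be the standard Gaussian density on $\R^d$. The Gaussian mixture model (GMM) with mixing measure $\mu$ has density
\[
f_\mu(x)=\int\phi(x-\theta)\,\mu(\de\theta).
\]
We write $\mathcal P(\Theta)$ for the probability measures on $\Theta$, and $\M=\{f_\mu:\mu\in\mathcal P(\R^d)\}$. Throughout, $X_1,\dots,X_n$ are independent with density $f_*=f_{\mu_*}\in\M$, and
\[
L_n(f)=\frac1n\sum_{i=1}^n\log f(X_i),\qquad \hat L_n=\sup_{f\in\M}L_n(f).
\]
An NPMLE $\hat f_n$ is a maximizer of $L_n$ over the whole of $\M$; see \cite{KW,Lindsay}. In practice one computes an \emph{approximate} NPMLE, that is, some $\tilde f_n\in\M$ with
\begin{equation}\label{eq:approx}
L_n(\tilde f_n)\ge\hat L_n-\varepsilon_n .
\end{equation}
We measure accuracy by $\He^2(f,g)=\int(\sqrt f-\sqrt g)^2$ and $\KL(f\|g)=\int f\log(f/g)$, and recall that $\He^2\le\KL$.

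Suppose that $\mu_*$ is compactly supported. Zhang \cite{Zhang} for $d=1$, and Saha and Guntuboyina \cite{SG} for all $d$, showed that $\He^2(f_*,\hat f_n)$ is $O((\log n)^{d+1}/n)$. Ghosh, Guntuboyina, Mukherjee and Tran \cite[Theorem 2.1]{GGMT} allowed a general tolerance $\varepsilon_n$ and treated the KL loss. They proved that, with high probability,
\begin{equation}\label{eq:old}
\begin{aligned}
\He^2(f_*,\tilde f_n)&\le\varepsilon_n+C\frac{(\log n)^{d+1}}n,\\
\KL(f_*\|\tilde f_n)&\le C\Big(\varepsilon_n\log\min\{\varepsilon_n^{-1},n\}+\frac{(\log n)^{d+2}}n\Big),
\end{aligned}
\end{equation}
where the second bound requires the first to be below an absolute constant.

The Hellinger theory has advanced since. Hundrieser and Manole \cite{HM} established rate optimality of the NPMLE for $d=1$, in particular the rate $(\log n)/n$ for sub-Gaussian $\mu_*$. Wang and Li \cite{WL} obtained $(\log n)^d/n$ for all $d$, which matches the sub-Gaussian lower bound of Kim and Guntuboyina \cite{KG}. Compact support permits a faster rate. For $d=1$ the minimax rate is $\log n/(n\log\log n)$, by a lower bound of Polyanskiy and Wu \cite{PW} and an upper bound of Chen and Wu \cite{CW} for the Le Cam--Birg\'e estimator. For the NPMLE \emph{constrained} to a known compact set in $\R^d$, Jiang \cite{Jiang} has the bound $(\log n)^{d+1}/(n(\log\log n)^d)$. Han, Shen and Wu \cite{HSW} show that the NPMLE constrained to a cube has $O((\log n/\log\log n)^d)$ atoms. As they point out, the unconstrained estimator is harder to analyse, because its atoms can a priori only be localized to a ball of radius of order $\sqrt{\log n}$.

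In this paper we find the first-order asymptotics of both risks for the unconstrained NPMLE in every fixed dimension, together with the sharp dependence of the KL loss on $\varepsilon_n$.

\section{Key ideas and main results}

\subsection{The effective dimension of the NPMLE: a brief overview}

In a regular model with $N$ parameters, the maximum likelihood estimator has KL risk about $N/(2n)$ and squared Hellinger risk about $N/(4n)$. We show that, in the worst case, the NPMLE behaves in just this way, with $N$ the number of moments of $\mu_*$ that the data can detect. There are three ingredients.

First, we split the sample space into a \emph{bulk}, where every competitive density is uniformly close to $f_*$ in ratio, and the remaining \emph{edge}. In the bulk the log-likelihood is nearly quadratic. Its fluctuations are bounded by projection, which loses neither a logarithm nor a constant.

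Second, positivity of the mixing measure controls the distant atoms. Their contributions cannot cancel, so they are all small, and a crude approximation of them suffices. They add only $o(N)$ dimensions.

Third, at the edge $\log f$ need only be known to within a negative power of $\log n$. At that resolution the logarithmic GMM densities have entropy $(\log n)^{d/2+o(1)}$, which is again $o(N)$.

\subsection{Main results}

For $\beta\ge2$ and $\sigma>0$, let $\T_\beta(\sigma)$ be the set of $\mu\in\mathcal P(\R^d)$ with $\int\exp((|\theta|/\sigma)^\beta)\,\de\mu\le2$. We consider the following classes $\mathcal C$ of true mixing measures, each with a number $\kappa$:
\[
\mathcal C=\mathcal P(\Theta),\ \ \Theta\text{ compact},\ \ \kappa=1;
\qquad\qquad
\mathcal C=\T_\beta(\sigma),\ \ \beta>2,\ \ \kappa=\frac{\beta}{\beta-2}.
\]
The effective dimension is
\[
N_n=\frac1{d!}\Big(\frac{\kappa\log n}{\log\log n}\Big)^d .
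\]

\subsubsection{Stability phenomena}

For $f\in\M$, let $\varepsilon(f)=\hat L_n-L_n(f)$ be its optimization error.

\begin{theorem}\label{thm:stab}
For every $\eta\in(0,1]$ there is a constant $C=C(\mathcal C,d,\eta)$ with the following property. Let $\mu_*\in\mathcal C$, $n\ge3$ and $t\ge1$. With probability at least $1-e^{-t}$, every $f\in\M$ satisfies
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle \He^2(f_*,f)\le(1+\eta)\Big(\varepsilon(f)+\frac{N_n}n\Big)+\frac{Ct}n$;
\item $\displaystyle \KL(f_*\|f)\le(1+\eta)\Big(\sqrt{\varepsilon(f)}+\sqrt{\frac{N_n}{2n}}\Big)^2+\frac{Ct}n$;
\item $\displaystyle \varepsilon(f)\le(1+\eta)\Big(\sqrt{\KL(f_*\|f)}+\sqrt{\frac{N_n}{2n}}\Big)^2+\frac{Ct}n$.
\end{enumerate}
\end{theorem}

\noindent\textbf{KL risk bounds.} Compared with \eqref{eq:old}, part (ii) reduces the statistical term by a factor of order $(\log n)^2(\log\log n)^d$. It also removes the logarithm that multiplies $\varepsilon_n$, the smallness condition, and the need for compact support. Although it concerns the larger loss, it is smaller than the Hellinger bound of \cite{WL} by a factor of order $(\log\log n)^d$ on these classes.

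\noindent\textbf{Approximate NPMLEs.} Parts (ii) and (iii) are converse to each other. If $n\varepsilon_n/N_n\to\infty$, they place the set of solutions of \eqref{eq:approx} between two KL balls of radii $(1\pm o(1))\varepsilon_n$ around $f_*$. So the coefficient of $\varepsilon(f)$ in (ii) cannot be taken below one. Theorem~\ref{thm:wilks} shows that (ii) is also attained when $\varepsilon_n$ is of order $N_n/n$. In (i) the coefficient of $\varepsilon(f)$ is $1+\eta$, whereas in the first line of \eqref{eq:old} it is exactly one; the gain there is in the statistical term.

\subsubsection{Exact minimaxity}

\begin{theorem}\label{thm:minimax}
Let $\mathcal C=\mathcal P(\Theta)$ with $\Theta$ compact with nonempty interior, or let $\mathcal C=\T_\beta(\sigma)$ with $\beta>2$. Let $\tilde f_n$ be an estimator satisfying \eqref{eq:approx} with deterministic $\varepsilon_n=o(N_n/n)$, for instance an NPMLE. Then, as $n\to\infty$,
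\begin{align*}
\sup_{\mu_*\in\mathcal C}\E\,\KL(f_*\|\tilde f_n)&\sim\inf_{\check f}\sup_{\mu_*\in\mathcal C}\E\,\KL(f_*\|\check f)\sim\frac{N_n}{2n},\\
\sup_{\mu_*\in\mathcal C}\E\,\He^2(f_*,\tilde f_n)&\sim\inf_{\check f}\sup_{\mu_*\in\mathcal C}\E\,\He^2(f_*,\check f)\sim\frac{N_n}{4n}.
\end{align*}
The infima are over all density estimators based on $X_1,\dots,X_n$.
\end{theorem}

Thus the NPMLE attains the minimax constant on all these classes at once, without knowing $\Theta$, $\beta$ or $\sigma$. In the compact case the constant does not depend on $\Theta$. For the order of the Hellinger risk when $d=1$, see the earlier work \cite{PW,CW,HM}. To our knowledge the constants are new in every dimension, as is the rate of the unconstrained NPMLE in KL loss for every $d$ and in Hellinger loss for $d\ge2$. If $\Theta$ has empty interior, the upper bounds still hold, but we do not claim that they are optimal.

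\subsubsection{Concentration phenomena for the likelihood ratio}

Let $\Lambda_n=n(\hat L_n-L_n(f_*))$. For compactly supported $\mu_*$, it is shown in \cite[Theorem 2.6]{GGMT} that $\Lambda_n=o(\sqrt n)$ in $L^2$. By a result of Zhang and Volgushev \cite{ZV} on the constrained statistic, $\Lambda_n$ diverges when $\mu_*$ is not finitely discrete. Taking $f=f_*$ in Theorem~\ref{thm:stab}(iii) gives $\Lambda_n\le(1+\eta)N_n/2+Ct$ with probability at least $1-e^{-t}$. This bound, and the risks above, are attained at fixed mixing measures.

\begin{theorem}\label{thm:wilks}
Let $\mu_*$ be a fixed compactly supported measure that dominates a positive multiple of Lebesgue measure on some cube, and take $\kappa=1$. Then, in probability,
\[
\frac{2\Lambda_n}{N_n}\to1,\qquad \frac{2n\,\KL(f_*\|\hat f_n)}{N_n}\to1,\qquad\frac{4n\,\He^2(f_*,\hat f_n)}{N_n}\to1 .
\]
Moreover, if $2n\varepsilon_n/N_n\to b^2$ with $0\le b<\infty$, then in probability
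\[
\frac{2n}{N_n}\sup\big\{\KL(f_*\|f):f\in\M,\ \varepsilon(f)\le\varepsilon_n\big\}\to(1+b)^2 .
\]
\end{theorem}

\subsubsection{Sub-Gaussian mixing measures}

The number $\kappa$ diverges as $\beta\downarrow2$, and at $\beta=2$ the rate changes.

\begin{theorem}\label{thm:subg}
Let $\mu_*\in\T_2(\sigma)$, $\eta\in(0,1]$, $n\ge3$ and $t\ge1$. With probability at least $1-e^{-t}$, every $f\in\M$ satisfies
\[
\KL(f_*\|f)\le(1+\eta)\,\varepsilon(f)+C(d,\sigma,\eta)\,\frac{(\log n)^d+t\log n}n .
\]
\end{theorem}

This extends the rate $(\log n)^d/n$ of \cite{HM,WL} to KL loss and to approximate NPMLEs. For sub-Gaussian classes that rate cannot be improved even in Hellinger loss \cite{PW,KG,WL}. We do not determine the constant in this case.

\subsubsection{The complexity of logarithmic GMM densities}

Let $B_R$ be the closed ball of radius $R$ about $0$, and let $\M_R=\{f\in\M:f(0)\ge(2\pi)^{-d/2}e^{-R^2/2}\}$.

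\begin{theorem}\label{thm:entropy}
Let $R\ge2$, $0<\epsilon\le1/2$ and $a=\log(R/\epsilon)$. The class $\{\log f:f\in\M_R\}$ has an $\epsilon$-net in $L^\infty(B_R)$ of log-cardinality at most $C_d(R+\sqrt a)^d\,a^{d/2+1}$.
\end{theorem}

When $R^2\asymp|\log\epsilon|$, this is the order $|\log\epsilon|^{d+1}$ of the bracketing bound in \cite[Theorem 2.5]{GGMT}. We need the coarser regime in which $\epsilon$ is a negative power of $R$. There the entropy is proportional to the volume of $B_R$, up to powers of $\log R$.

\section{Proof ideas and main proofs}

The lemmas stated in this section are proved in Appendix~\ref{app:lemmas}, and Theorem~\ref{thm:entropy} is proved in Appendix~\ref{app:entropy}.

\subsection{The bulk and the edge}\label{sec:setup}

Let $P$ be the law of $X_1$, let $P_n$ be the empirical measure, and let $\nu_n=P_n-P$. The symbols $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $\dist$ refer to $L^2(P)$, and $Z$ is a standard Gaussian vector. With $K(f)=\KL(f_*\|f)$ and $u_f=\log(f_*/f)$, we have
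\begin{equation}\label{eq:basic}
L_n(f_*)-L_n(f)=K(f)+\nu_nu_f .
\end{equation}
We set
\[
\ell=\log n,\qquad\tau=1/\ell,\qquad N=N_n,\qquad N_0=N/\log\ell .
\]

Fix a small $\eta>0$. Until Section~\ref{sec:subg} we assume that $\mu_*\in\T_\beta(\sigma)$ with $\beta>2$, and we write $\kappa_\beta=\beta/(\beta-2)$. This covers the compact case, because $\mathcal P(\Theta)\subset\T_\beta(\sigma)$ for every $\beta$ and a suitable $\sigma$. In that case we keep $\kappa=1$ in the definition of $N$, and choose $\beta$ so large that $\kappa_\beta^d<1+\eta$.

Constants $c,C>0$ may depend on $d,\beta,\sigma,\eta$ and on a number $K_0\ge1$, which is fixed in Section~\ref{sec:stabproof} in terms of $d,\beta,\sigma,\eta$. Unless stated otherwise, $n$ exceeds a threshold that depends on the same parameters.

Since $f_*(x)\le\phi(x/2)+\mu_*(|\theta|>|x|/2)$, we have $f_*(x)\le Ce^{-2c_0|x|^2}$ for some $c_0>0$. We may therefore fix $R=C_0\sqrt\ell$, with $C_0\ge3$, so that
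\begin{equation}\label{eq:R}
f_*<1/n\ \text{ outside }B_R,\qquad P\big[e^{c_0|x|^2}\one_{B_R^c}\big]\le n^{-2}.
\end{equation}
For each $f=f_\mu$, the function $\Phi_f=\log(f/\phi)=\log\int e^{x\cdot\theta-|\theta|^2/2}\,\de\mu$ is convex. Let $q=\beta/(\beta-1)\in(1,2)$. Jensen's inequality and the bound $x\cdot\theta\le(\sigma|x|)^q+(|\theta|/\sigma)^\beta$ give the first estimate below, and convexity then gives the second:
\begin{equation}\label{eq:Phi}
|\Phi_{f_*}(x)|\le C(1+|x|)^q,\qquad|\nabla\Phi_{f_*}(x)|\le C(1+|x|)^{q-1}.
\end{equation}

Define $w(f)\ge0$ by $f(0)=(2\pi)^{-d/2}e^{-w(f)^2/2}$. The gradient estimate behind the next lemma is well known \cite{JZ,SG}.

\begin{lemma}\label{lem:lip}
For all $f\in\M$ and $x\in\R^d$,
\[
f(x)\ge(2\pi)^{-d/2}e^{-(w(f)+|x|)^2/2},\qquad|\nabla\log f(x)|\le w(f)+|x| .
\]
Moreover $w(f)\le\sqrt{2K(f)}+C(d,\beta,\sigma)$.
\end{lemma}

Jia, Polyanskiy and Wu \cite{JPW} proved that $\KL\asymp\He^2$ when both mixing measures are compactly supported or sufficiently light-tailed. We need a version with no tail condition on the second measure.

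\begin{lemma}\label{lem:chi}
If $f\in\M$ and $w(f)\le w_0$, then, with $C$ depending also on $w_0$,
\[
P\big[e^{u_f}\one_{\{u_f>1\}}\big]\le C\,P(u_f>1),\qquad K(f)\le P\big[e^{|u_f|}-1-|u_f|\big]\le C\,\He^2(f_*,f).
\]
\end{lemma}

For $n^{-1}\le\delta^2\le2K_0$, let $\B_\delta=\{f\in\M:K(f)\le\delta^2\}$. This set is convex. By Lemma~\ref{lem:lip}, every $f\in\B_\delta$ has $w(f)\le C$, so $f\in\M_R$ and $\log f$ is $2R$-Lipschitz on $B_{R+1}$. The \emph{bulk} at scale $\delta$ is
\[
S=\{x:f_*(x)\ge\ell^{2d+2}\delta^2\}\subset B_R .
\]
Let $\Psi(y)=y-1-\log y\ge0$, so that $K(f)=P\Psi(f/f_*)$, and define
\[
g_f=(f/f_*-1)\one_S,\qquad \Ke(f)=P\big[\Psi(f/f_*)\one_{S^c}\big].
\]

\begin{lemma}\label{lem:bulk}
We have $P(S^c)\le\ell^{3d+2}\delta^2$. Every $f\in\B_\delta$ satisfies $|g_f|\le\tau$, $\|g_f\|\le2\delta$, and
\begin{gather*}
K(f)=\big(\tfrac12+O(\tau)\big)\|g_f\|^2+\Ke(f),\\
\big(\tfrac14-O(\tau)\big)\|g_f\|^2\le\He^2(f_*,f)\le\big(\tfrac14+O(\tau)\big)\|g_f\|^2+\Ke(f).
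\end{gather*}
\end{lemma}

Finally, we record a relative-error form of the Taylor approximation used for moment matching in \cite{GvdV,Zhang,SG}.

\begin{lemma}\label{lem:rank}
Let $I,J\subset\R^d$ be bounded and let $a\ge\max\{1,\diam(I)\diam(J)\}$. There are continuous functions $\xi_i,\zeta_i$, $1\le i\le C_da^d$, such that
\[
\Big|\phi(x-\theta)-\sum_i\xi_i(x)\zeta_i(\theta)\Big|\le e^{-a}\phi(x-\theta),\qquad x\in I,\ \theta\in J .
\]
\end{lemma}

\subsection{The dimension of a KL ball}

The constant in our theorems comes from the following proposition.

\begin{proposition}\label{prop:dim}
There are linear spaces $W\subset V\subset U$ of bounded functions, depending on $f_*$, $n$ and $\delta$, with
\[
\dim W\le CN_0,\qquad\dim V\le(1+\eta)N,\qquad\dim U\le C\ell^d,
\]
such that for every $f\in\B_\delta$ we have $\dist(g_f,V)\le\tau^2\delta$, and $g_f$ is within $n^{-3}$ of $U$ in the supremum norm.
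\end{proposition}

\begin{proof}
We may assume that $S\ne\emptyset$, so $\delta<1$. Write $a\lessapprox b$ if $a\le\exp(C\ell^{q/2})\,b$. Powers of $\ell$ are $\lessapprox1$, and $f_*\lessapprox\phi\lessapprox f_*$ on $B_R$ by \eqref{eq:Phi}. Let $m=\ell/(\log\ell)^4$, and call a quantity \emph{negligible} if it is $\lessapprox e^{-m}\delta$. Since $q<2$, a negligible quantity is at most $\tau^2\delta$ for large $n$.

Let $\rho^2=4\log(1/\delta)+C_1\ell^{q/2}$, with $C_1$ so large that $S\subset B_\rho$. Then $1\le\rho\le R/2$. Also $\delta^2\lessapprox\phi$ on $B_\rho$, and $\phi\le\delta^2$ on $\partial B_\rho$. Write
\[
[F]_\Omega=\Big(\int_\Omega F^2/\phi\Big)^{1/2},\qquad[F]=[F]_{\R^d},\qquad\iota F=F\one_S/f_* .
\]
Then $g_f=\iota(f-f_*)$ and $\|\iota F\|\lessapprox[F]_{B_\rho}$. Define
\[
A_\theta(x)=\frac{\phi(x-\theta)}{\sqrt{\phi(x)}}=(2\pi)^{-d/4}e^{|\theta|^2/2}e^{-|x-2\theta|^2/4}.
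\]
Let $x_\theta$ be the point of $B_\rho$ nearest to $2\theta$, and let $\omega(\theta)=A_\theta(x_\theta)$. For $x\in B_\rho$ we have $|x-2\theta|^2\ge|x-x_\theta|^2+|x_\theta-2\theta|^2$, so
\begin{equation}\label{eq:bump}
A_\theta(x)\le\omega(\theta)\,e^{-|x-x_\theta|^2/4},\qquad x\in B_\rho .
\end{equation}
Now fix $f=f_\mu\in\B_\delta$.

\step{Step 1: atoms beyond $\rho/2$.} Average the inequality $f\le2f_*+2(\sqrt f-\sqrt{f_*})^2$ over the ball of radius $1/R$ about $x\in B_\rho$. As $\log f$ and $\log f_*$ are $2R$-Lipschitz there,
\begin{equation}\label{eq:fphi}
f(x)\le Cf_*(x)+CR^d\delta^2\lessapprox\phi(x),\qquad x\in B_\rho .
\end{equation}
In particular, $\int A_\theta(y)\,\de\mu=f(y)/\sqrt{\phi(y)}\lessapprox\delta$ for $y\in\partial B_\rho$.

If $\rho/2<|\theta|\le2R$, then $x_\theta\in\partial B_\rho$ and $\log A_\theta$ is $CR$-Lipschitz on $B_\rho$. Hence $\omega(\theta)\le C\sum_yA_\theta(y)$, where $y$ runs over a $1/R$-net of $\partial B_\rho$ with at most $C\ell^d$ points. If $|\theta|>2R$, then $\omega(\theta)\le e^{\rho^2/4-R^2/2}\le n^{-3}$. Therefore
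\begin{equation}\label{eq:far}
\int_{|\theta|>\rho/2}\omega\,\de\mu\lessapprox\delta .
\end{equation}

\step{Step 2: a moment bound.} Let $\mu_1$ be the restriction of $\mu$ to $B_{\rho/2}$, and let $f_1=f_{\mu_1}$. We claim that
\begin{equation}\label{eq:L2}
[f_1-f_*]\lessapprox\delta .
\end{equation}
On $B_\rho$, \eqref{eq:fphi} gives $(f-f_*)^2/\phi\lessapprox(\sqrt f-\sqrt{f_*})^2$, and \eqref{eq:far} gives $0\le(f-f_1)/\sqrt\phi\lessapprox\delta$. So $[f_1-f_*]_{B_\rho}\lessapprox\delta$. Next let $|x|=\rho+s$ with $s>0$, and let $y=\rho x/|x|$. If $2\theta\in B_\rho$, then $A_\theta(x)\le e^{-s^2/4}A_\theta(y)$. Hence $f_1(x)/\sqrt{\phi(x)}\lessapprox\delta e^{-s^2/4}$. By \eqref{eq:Phi}, also $f_*(x)/\sqrt{\phi(x)}\lessapprox\delta e^{-s^2/4+Cs^q}$. Integrating the squares proves \eqref{eq:L2}.

Fix $\gamma>0$ with $(1+\gamma)^{2d}\kappa_\beta^d<(1+\eta)\kappa^d$, and let $k$ be an even integer with $k\sim(1+\gamma)\kappa_\beta\,\ell/\log\ell$. The tail condition gives $\int|\theta|^j\,\de\mu_*\le C^jj^{j/\beta}$. Since $\frac12-\frac1\beta=\frac1{2\kappa_\beta}$ and $k^{k/\kappa_\beta}=n^{1+\gamma+o(1)}$, we get
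\begin{equation}\label{eq:truemom}
\frac1{\sqrt{j!}}\int|\theta|^j\,\de\mu_*\le\big(Cj^{-1/(2\kappa_\beta)}\big)^j\le2^{-j}n^{-1/2}\le2^{-j}\delta,\qquad j\ge k .
\end{equation}
For a unit vector $v$, the Hermite polynomial $H_j$ satisfies $\E H_j((\theta+Z)\cdot v)=(\theta\cdot v)^j$ and $\E H_j(Z\cdot v)^2=j!$. By Cauchy--Schwarz, \eqref{eq:L2} and \eqref{eq:truemom}, it follows that $\int(\theta\cdot v)^j\,\de\mu_1\lessapprox\delta\sqrt{j!}$ for $j\ge k$. For even $j$, the average of $(\theta\cdot v)^j$ over $v$ is at least $cj^{-d/2}|\theta|^j$. Stirling's formula now gives
\begin{equation}\label{eq:mom}
\int|\theta|^j\,\de\mu_1\lessapprox\delta\,(j/e)^{j/2},\qquad j\text{ even},\ k\le j\le R^2 .
\end{equation}
So for these $j$ the shell $\{j\le|\theta|^2<j+2\}$ has $\mu_1$-mass $\lessapprox\delta e^{-j/2}$, while $\omega\le e^{j/2+1}$ on it. Let $\mu_0$ be the restriction of $\mu_1$ to $\{|\theta|^2<k\}$, and let $f_0=f_{\mu_0}$. Summing over the shells and adding \eqref{eq:far}, we obtain
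\begin{equation}\label{eq:outer}
\int\omega\,\de(\mu-\mu_0)\lessapprox\delta .
\end{equation}

\step{Step 3: inner atoms.} Let $k'=\lceil(1+\gamma)k\rceil$, and let $\Pi$ be the space of polynomials of degree less than $k'$. In the Hermite decomposition of $L^2(\phi)$, the component of degree $j$ of $\phi(\cdot-\theta)/\phi$ has squared norm $|\theta|^{2j}/j!$. For $|\theta|^2\le k$, the Chernoff bound for a Poisson variable of mean $k$ gives
\[
\sum_{j\ge k'}\frac{|\theta|^{2j}}{j!}\le\Big(\frac{|\theta|^2}k\Big)^k\sum_{j\ge k'}\frac{k^j}{j!}\le\Big(\frac{e|\theta|^2}k\Big)^ke^{-2ck}.
\]
By Minkowski's inequality and \eqref{eq:mom} with $j=k$, the distance in $L^2(\phi)$ from $f_0/\phi$ to $\Pi$ is $\lessapprox e^{-ck}\delta$. By \eqref{eq:truemom}, the same is true of $f_*/\phi$. Since $k/m\to\infty$,
\begin{equation}\label{eq:inner}
[f_0-f_*-\phi Q]\ \text{ is negligible for some }Q\in\Pi .
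\end{equation}

\step{Step 4: outer atoms.} Partition $B_{2R}$ into at most $C(\ell/m)^{d/2}$ Borel sets $J$ of diameter at most $\sqrt m$. Let $I_J$ be the set of points of $B_\rho$ within $2\sqrt m$ of $\{x_\theta:\theta\in J\}$. The map $\theta\mapsto x_\theta$ is $2$-Lipschitz, so $\diam(I_J)\le6\sqrt m$. Apply Lemma~\ref{lem:rank} to each pair $(I_J,J)$ with $a=6m$, and let $W_0$ be the span of all the resulting functions $\xi_i\one_{I_J}$. Then
\[
\dim W_0\le C(\ell/m)^{d/2}m^d=C\ell^d/(\log\ell)^{2d}\le CN_0 .
\]
For $\theta\in J$, the function $\one_{I_J}\sum_i\xi_i\,\zeta_i(\theta)/\sqrt\phi$ is within $e^{-m}\omega(\theta)$ of $A_\theta$ throughout $B_\rho$. On $I_J$ this follows from Lemma~\ref{lem:rank}, and off $I_J$ it follows from \eqref{eq:bump}. For $|\theta|>2R$ we approximate $A_\theta$ by zero, with error at most $n^{-3}$. Put $W=\iota W_0$. Integrating in $\theta$ and using \eqref{eq:outer}, we find that
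\begin{equation}\label{eq:W}
\dist(\iota f_\lambda,W)\ \text{ is negligible for every measure }0\le\lambda\le\mu-\mu_0 .
\end{equation}

\step{Step 5: the spaces $V$ and $U$.} Let $V=W+\iota(\phi\Pi)$. By \eqref{eq:inner} and \eqref{eq:W}, $\dist(g_f,V)$ is negligible. Since $\dim\Pi\sim(k')^d/d!$, the choice of $\gamma$ gives $\dim V\le(1+\eta)N$.

Finally, apply Lemma~\ref{lem:rank} with $I=B_R$, $J=B_{2R}$ and $a=8R^2$. Atoms outside $B_{2R}$ contribute at most $e^{-R^2/2}$ to $f$ on $B_R$. So on $B_R$ the density $f$ is uniformly within $n^{-4}$ of the span of the $\xi_i$, of which there are at most $C\ell^d$. Let $U$ be spanned by $V$, $\one_S$ and the functions $\iota\xi_i$. As $f_*\ge1/n$ on $S$, this space has the required property.
\end{proof}

\subsection{Expansion of the log-likelihood}

\begin{proposition}\label{prop:exp}
Let $t\ge1$ and $\Delta=\delta\sqrt{(N_0+t)/n}+(N_0+t)/n$. With probability at least $1-Ce^{-t}$, every $f\in\B_\delta$ satisfies
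\[
|\nu_ng_f|\le(1+\eta)^2\|g_f\|\sqrt{N/n}+C\Delta,\qquad|\nu_n(u_f+g_f)|\le C\Delta .
\]
\end{proposition}

We use two standard inequalities. \emph{Bernstein's inequality} \cite[Theorem 2.10]{BLM} states that if $P[e^{|h|/b}-1-|h|/b]\le v/b^2$, then $|\nu_nh|\le2\sqrt{vt/n}+bt/n$ with probability at least $1-2e^{-t}$. The condition holds, in particular, if $|h|\le b$ and $\|h\|^2\le v$. \emph{Talagrand's inequality} \cite[Theorem 4]{Massart} states that for a countable class of functions with $|h|\le1$ and $\|h\|\le\delta$, with probability at least $1-e^{-t}$,
\[
\sup|\nu_nh|\le(1+\eta)\,\E\sup|\nu_nh|+C\delta\sqrt{t/n}+Ct/n .
\]
We apply it only to classes that are separable in the supremum norm, so countability is no restriction.

We also need a projection bound. On the unit ball of a finite-dimensional space $Y\subset L^2(P)$, expansion in an orthonormal basis gives $\E\sup|\nu_nh|\le\sqrt{\dim Y/n}$. Now let $Y\subset U$. Consider a class of functions $h$ such that $\|h\|\le\delta'$, $\dist(h,Y)\le\tau\delta$, and $h$ is uniformly within $n^{-2}$ of some $h'\in U$. Split $h'$ into its projection on $Y$ and a remainder in $U$. Since $\tau^2\dim U\le CN_0$, we obtain
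\begin{equation}\label{eq:proj}
\E\sup|\nu_nh|\le\delta'\sqrt{\dim Y/n}+C\delta\sqrt{N_0/n}.
\end{equation}
The same argument bounds the Rademacher averages of the class by the same quantity.

\begin{proof}[Proof of Proposition~\ref{prop:exp}]
\step{Step 1: the linear term.} Let $h_f=\delta g_f/\max\{\|g_f\|,\tau\delta\}$. Then $|h_f|\le1$ and $\|h_f\|\le\delta$. By Proposition~\ref{prop:dim}, \eqref{eq:proj} applies to these functions with $Y=V$. Talagrand's inequality gives $\sup|\nu_nh_f|\le(1+\eta)^2\delta\sqrt{N/n}+C\Delta$. Multiply by $\max\{\|g_f\|,\tau\delta\}/\delta$, which is at most $2$. As $\tau^2N\le N_0$, the first assertion follows.

\step{Step 2: the remainder in the bulk.} We have $(u_f+g_f)\one_S=g_f-\log(1+g_f)$. On $[-\tau,\tau]$, the map $y\mapsto y-\log(1+y)$ is $2\tau$-Lipschitz and vanishes at $0$. Symmetrization, the contraction principle \cite[Theorem 4.12]{LT} and \eqref{eq:proj} bound the expected supremum of $|\nu_n((u_f+g_f)\one_S)|$ by $C\tau\delta\sqrt{N/n}\le C\Delta$. By Talagrand's inequality, the supremum is at most $C\Delta$ with probability at least $1-e^{-t}$.

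\step{Step 3: the edge.} Let $G=B_R\setminus S$ and $\epsilon_j=2^{-j}\ell^{-2d-1}$ for $j\ge0$. Equip $\B_\delta$ with the distance $\sup_{B_R}|\log f-\log f'|$. By Theorem~\ref{thm:entropy}, applied at $\epsilon_j/2$, it has an $\epsilon_j$-net $\mathcal F_j\subset\B_\delta$ with
\[
\log|\mathcal F_j|\le C\ell^{d/2}(\log\ell)^{d/2+1}(1+j)^{d+1}\le CN_0(1+j)^{d+1}.
\]
Let $\pi_jf$ be a point of $\mathcal F_j$ nearest to $f$. The increment $(u_{\pi_{j+1}f}-u_{\pi_jf})\one_G$ is bounded by $2\epsilon_j\le2^{1-j}$. By Lemma~\ref{lem:bulk}, its norm is at most $2\epsilon_j\sqrt{P(G)}\le2^{1-j}\delta$. Bernstein's inequality and a union bound show that, outside probability $2e^{-t-j}$, all increments of level $j$ have $|\nu_n(\cdot)|\le C2^{-j}(1+j)^{d+1}\Delta$. Summing over $j$,
\begin{equation}\label{eq:root}
\sup_{f\in\B_\delta}|\nu_n(u_f\one_G)|\le\max_{f\in\mathcal F_0}|\nu_n(u_f\one_G)|+C\Delta .
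\end{equation}
By Lemma~\ref{lem:chi}, each $u_f\one_G$ satisfies Bernstein's condition with $b=1$ and $v=C\delta^2$. So the maximum in \eqref{eq:root} is at most $C\Delta$ outside probability $2e^{-t}$.

\step{Step 4: the exterior.} Outside $B_R$, Lemma~\ref{lem:lip} gives $|u_f|\le CF$, where $F=c_0|x|^2\one_{B_R^c}$. By \eqref{eq:R}, $PF\le n^{-2}$ and $\E e^{nP_nF}\le(1+n^{-2})^n\le e$. Hence $\sup|\nu_n(u_f\one_{B_R^c})|\le Ct/n$ with probability at least $1-e^{-t}$.

Steps 2--4 together give the second assertion.
\end{proof}

\subsection{Stability in NPMLE: Proof of Theorem~\ref{thm:stab}}\label{sec:stabproof}

We first deal with distant densities. By Lemma~\ref{lem:lip}, every $f\in\M$ satisfies
\[
|u_f(x)-u_f(0)|\le(w(f)+w(f_*))|x|+|x|^2\le\tfrac\eta4K(f)+C(1+|x|^2).
\]
A Chernoff bound gives $P_n|x|^2\le C(1+t/n)$ with probability at least $1-e^{-t}/2$, for every $n$. On that event $|\nu_nu_f|\le\frac\eta2K(f)+C'(1+t/n)$ for all $f$, where $C'=C'(d,\beta,\sigma,\eta)\ge1$. We fix $K_0=2C'/\eta$. Then
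\begin{equation}\label{eq:large}
|\nu_nu_f|\le\eta K(f)+Ct/n\qquad\text{whenever }K(f)>K_0 .
\end{equation}
If $n$ is below the threshold of Section~\ref{sec:setup}, the inequality in \eqref{eq:large} holds for all $f\in\M$ after enlarging $C$. Whenever it holds, \eqref{eq:basic} gives $(1-\eta)K(f)\le\varepsilon(f)+Ct/n$, which implies (i) and (ii) for that $f$.

Now let $n$ be large. Apply Proposition~\ref{prop:exp} at the $O(\ell)$ scales $\delta^2=2^i/n\le2K_0$, $i\ge0$, with $t+N_0$ in place of $t$. All the conclusions hold together with probability at least $1-e^{-t}/2$. Given $f$ with $K(f)\le K_0$, use the smallest of these scales for which $f\in\B_\delta$. Then $\delta^2\le2K(f)+1/n$. Put
\[
z=\sqrt{\frac N{2n}},\qquad\alpha=\frac{\|g_f\|}{\sqrt2},\qquad\Err=\eta K(f)+\eta z^2+\frac{Ct}n .
\]
Since $N_0=o(N)$, the errors $C\Delta$ and $C\tau\delta^2$ are at most $\Err$ if the constant in $\Err$ is large enough. In the rest of this proof, the constants implied by $O(\cdot)$ are absolute.

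For $0\le s\le1$, the density $f_s=(1-s)f_*+sf$ lies in $\B_\delta$, and $g_{f_s}=sg_f$. By \eqref{eq:basic}, Lemma~\ref{lem:bulk} and Proposition~\ref{prop:exp},
\begin{equation}\label{eq:quad}
L_n(f_s)-L_n(f_*)=s\,\nu_ng_f-s^2\alpha^2-\Ke(f_s)+O(\Err),\qquad|\nu_ng_f|\le2\alpha z+O(\Err).
\end{equation}
We have $L_n(f_s)-L_n(f)\le\varepsilon(f)$, and $\Ke(f_s)\le s\Ke(f)$ by convexity of $\Psi$. Subtracting \eqref{eq:quad} at $1$ from \eqref{eq:quad} at $s<1$, and dividing by $1-s$, gives
\begin{equation}\label{eq:segment}
(1+s)\alpha^2+\Ke(f)-2\alpha z\le\frac{\varepsilon(f)+O(\Err)}{1-s}.
\end{equation}

Since $2\alpha z-s\alpha^2\le z^2/s$, we get $\alpha^2+\Ke(f)\le(\varepsilon(f)+O(\Err))/(1-s)+z^2/s$. The infimum of $a/(1-s)+z^2/s$ over $0<s<1$ is $(\sqrt a+z)^2$. Hence
\[
\sqrt{K(f)}\le\sqrt{\varepsilon(f)}+z+O(\sqrt\Err).
\]
Moving the term $O(\sqrt{\eta K(f)})$ to the left gives (ii), with $O(\sqrt\eta)$ in place of $\eta$.

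Taking $s=0$ in \eqref{eq:segment} and using Lemma~\ref{lem:bulk},
\[
\He^2(f_*,f)\le\tfrac12\alpha^2+\Ke(f)+O(\Err)\le\varepsilon(f)+2\alpha z-\tfrac12\alpha^2+O(\Err)\le\varepsilon(f)+2z^2+O(\Err).
\]
Bounding the term $K(f)$ in $\Err$ by (ii) gives (i), with $O(\eta)$ in place of $\eta$.

Finally, $\alpha\le(1+\eta)\sqrt{K(f)}$ by Lemma~\ref{lem:bulk}. So \eqref{eq:quad} at $s=1$, together with \eqref{eq:large} and the remark after it, shows that for all $n\ge3$ and $f\in\M$,
\[
|L_n(f_*)-L_n(f)-K(f)|\le2z\sqrt{K(f)}+O(\Err).
\]
Maximizing over the value of $K(f)$ gives $\hat L_n-L_n(f_*)\le(1+O(\eta))z^2+Ct/n$. Adding the upper bound on $L_n(f_*)-L_n(f)$ gives (iii), with $O(\eta)$ in place of $\eta$. As $\eta$ was arbitrary, the theorem follows. \hfill$\square$

\subsection{Exact minimaxity: Proof of Theorem~\ref{thm:minimax}}

\subsubsection{Upper bounds}

Integrating Theorem~\ref{thm:stab}(ii) over $t$ gives, uniformly over $\mathcal C$,
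\[
\E K(\tilde f_n)\le(1+o(1))\frac N{2n},\qquad\E\big[(nK(\tilde f_n)/N)^2\big]\le C .
\]
The first bound is the one required for the KL loss. The second shows that events of probability $o(1)$ contribute only $o(N/n)$ to the Hellinger risk. By Lemma~\ref{lem:bulk}, it remains to show that $\Ke(\tilde f_n)$ is of lower order. We do this by comparing $\tilde f_n$ with the mixture obtained by removing its distant atoms.

\begin{lemma}\label{lem:prune}
Let $\delta^2=\sqrt{\log\ell}\,N/n$. For every $f\in\M$ with $K(f)\le N/n$ there is $\bar f\in\B_\delta$ with
\[
\Ke(\bar f)\le\tau\delta^2,\qquad\|g_{\bar f}\|^2\le\|g_f\|^2+\tau\delta^2,\qquad\dist(g_f-g_{\bar f},W)\le\tau\delta .
\]
\end{lemma}

Take this $\delta$ and $t=N_0$, so that $\Delta$ and $\tau\delta^2$ are $o(N/n)$. Let $\mathcal H$ be the class of all $h=g_f-g_{f'}$ with $f,f'\in\B_\delta$ and $\dist(h,W)\le\tau\delta$. By \eqref{eq:proj} with $Y=W$, we have $\E\sup_{\mathcal H}|\nu_nh|=o(N/n)$. So with probability $1-o(1)$, uniformly over $\mathcal C$, three things hold: $K(\tilde f_n)\le N/n$, the conclusion of Proposition~\ref{prop:exp}, and $\sup_{\mathcal H}|\nu_nh|=o(N/n)$.

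On this event apply Lemma~\ref{lem:prune} to $f=\tilde f_n$. Then
\begin{align*}
-\varepsilon_n\le L_n(f)-L_n(\bar f)&=K(\bar f)-K(f)+\nu_n(g_f-g_{\bar f})+o(N/n)\\
&\le-\Ke(f)+o(N/n).
\end{align*}
Thus $\Ke(\tilde f_n)=o(N/n)$, and Lemma~\ref{lem:bulk} gives $\He^2(f_*,\tilde f_n)\le\frac12K(\tilde f_n)+o(N/n)$ on the event. Taking expectations, $\E\He^2(f_*,\tilde f_n)\le(1+o(1))N/(4n)$ uniformly over $\mathcal C$.

\subsubsection{Lower bounds}

As in \cite{PW}, we perturb a mixing density by bounded functions. Here we must keep almost all of the $N$ available directions. Let $\lambda$ be the uniform distribution on an axis-parallel cube of side $2a$. We consider two cases.
\begin{enumerate}[label=(\Alph*)]
\item $\kappa=1$, and $\mu_*\ge p\lambda$ is compactly supported. Here $\mu_*$, the cube and $p>0$ are fixed.
\item $\kappa=\beta/(\beta-2)$, the cube is centred at $0$, and $\mu_*$ is $p\lambda$ plus an atom of mass $1-p$ at $0$. Here $p=e^{-\ell/\log\ell}$ and $(a\sqrt d/\sigma)^\beta=\ell/(2\log\ell)$.
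\end{enumerate}

\begin{lemma}\label{lem:sub}
Fix $\gamma\in(0,1)$. In either case, for large $n$, there are orthonormal functions $\psi_1,\dots,\psi_D\in L^2(P)$ of mean zero, with $D\sim(1-\gamma)^dN$, such that the vector $\psi=(\psi_i)$ satisfies $|\psi(x)|\le n^{1/2-\gamma/4}$ for all $x$. If $|\vartheta|\le n^{-1/2+\gamma/4}$, then $f^\vartheta=f_*(1+\vartheta\cdot\psi)$ belongs to $\M$, and its mixing measure is at most $\mu_*+p\lambda$.
\end{lemma}

For $\mathcal P(\Theta)$, use case (A) with $\mu_*=\lambda$ on a cube in $\Theta$. For $\T_\beta(\sigma)$, use case (B), in which $\int e^{(|\theta|/\sigma)^\beta}\de(\mu_*+p\lambda)\le1+2\sqrt p\le2$. In both cases the mixing measures of the $f^\vartheta$ lie in $\mathcal C$.

Let the coordinates of $\vartheta$ be independent, each with density $h^{-1}\cos^2(\pi s/(2h))$ on $[-h,h]$, where $h=\ell/\sqrt n$. This density has Fisher information $\pi^2/h^2=o(n)$. On the support of the prior we have $|\vartheta\cdot\psi|\le n^{-\gamma/5}$. So one observation has Fisher information $P[\psi_i^2/(1+\vartheta\cdot\psi)]=1+o(1)$ for $\vartheta_i$. The van Trees inequality \cite{GL} bounds the Bayes squared error below by the reciprocal of the sum of the prior information and the average sample information. Applied to each coordinate, it gives
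\begin{equation}\label{eq:vt}
\E|\check\vartheta-\vartheta|^2\ge(1-o(1))D/n\qquad\text{for every estimator }\check\vartheta .
\end{equation}

Under KL loss the Bayes estimator is the posterior mean of $f^\vartheta$. It equals $f^{\check\vartheta}$, where $\check\vartheta$ is the posterior mean of $\vartheta$. Since $\KL(f^\vartheta\|f^{\check\vartheta})=(\frac12+o(1))|\check\vartheta-\vartheta|^2$, the Bayes risk is at least $(1-o(1))D/(2n)$.

For Hellinger loss, given any density estimator $\check f$, put $\check\vartheta=2\int\psi\,(\check ff_*)^{1/2}$. Use $2\sqrt{1+y}=2+y+O(y^2)$, the identity $P\psi=0$ and Bessel's inequality. They give
\[
|\check\vartheta-\vartheta|\le2\He(f^\vartheta,\check f)+C\|(\vartheta\cdot\psi)^2\|=2\He(f^\vartheta,\check f)+o(n^{-1/2}).
\]
By \eqref{eq:vt}, the Bayes risk is at least $(1-o(1))D/(4n)$. Letting $\gamma\downarrow0$ completes the proof. \hfill$\square$

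\subsection{The likelihood ratio: Proof of Theorem~\ref{thm:wilks}}

Apply Lemma~\ref{lem:sub} in case (A), and let $\bar\psi=P_n\psi$. We have $P|\psi|^4/n\le Dn^{-\gamma/2}\to0$. Therefore $P_n\psi\psi^\top-I$ tends to $0$ in probability in the Frobenius norm. Also $n|\bar\psi|^2$ has mean $D$ and variance at most $2D+P|\psi|^4/n$, so $n|\bar\psi|^2/D\to1$ in probability. For fixed $s>0$ it follows that $f^{s\bar\psi}\in\M$ with probability tending to one, and that $\sup_x|\bar\psi\cdot\psi(x)|\to0$ in probability. Expanding the logarithm,
\begin{equation}\label{eq:ray}
L_n(f^{s\bar\psi})-L_n(f_*)=\Big(s-\frac{s^2}2+o_P(1)\Big)\frac Dn,\qquad K(f^{s\bar\psi})=\Big(\frac{s^2}2+o_P(1)\Big)\frac Dn .
\end{equation}
Take $s=1$ and let $\gamma\downarrow0$. Together with Theorem~\ref{thm:stab}(iii) at $f=f_*$, this proves that $2\Lambda_n/N\to1$.

Next use the notation of Section~\ref{sec:stabproof} with $f=\hat f_n$ and $t=N_0$. With probability tending to one, $\Err=O(\eta z^2)$ by Theorem~\ref{thm:stab}(ii), and \eqref{eq:quad} gives
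\[
(1-\eta)z^2\le\frac{\Lambda_n}n\le z^2-(\alpha-z)^2-\Ke(\hat f_n)+O(\eta z^2).
\]
Hence $\alpha=(1+O(\sqrt\eta))z$ and $\Ke(\hat f_n)=O(\eta z^2)$. As $\eta$ is arbitrary, Lemma~\ref{lem:bulk} gives the limits of both losses.

In the last assertion, the upper bound is Theorem~\ref{thm:stab}(ii). If $b=0$, the lower bound is attained by $\hat f_n$. If $b>0$, take $s=1+b'$ in \eqref{eq:ray}, with $0<b'<b$. Then
\[
\varepsilon(f^{s\bar\psi})=\big(b'^2+O(\gamma)+o_P(1)\big)z^2,\qquad K(f^{s\bar\psi})=\big((1+b')^2+O(\gamma)+o_P(1)\big)z^2,
\]
with implied constants depending on $b$ and $d$. Let $\gamma\downarrow0$ and then $b'\uparrow b$. \hfill$\square$

\subsection{Sub-Gaussian mixing measures: Proof of Theorem~\ref{thm:subg}}\label{sec:subg}

The following did not use $\beta>2$: the choice \eqref{eq:R}, Lemmas~\ref{lem:lip}, \ref{lem:bulk} and \ref{lem:rank}, the bound \eqref{eq:large} with its extension to bounded $n$, and the uniform approximation in Step 5 of Proposition~\ref{prop:dim}. Let $U$ be spanned by $\one_S$ and the functions $\iota\xi_i$ of that step. Run the proof of Proposition~\ref{prop:exp} with $V=U$ and $N=N_0=C\ell^d\ge\dim U$. Everything holds except the appeal to Lemma~\ref{lem:chi} after \eqref{eq:root}. So with probability at least $1-Ce^{-t}$,
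\[
\sup_{f\in\B_\delta}|\nu_nu_f|\le\max_{f\in\mathcal F_0}|\nu_n(u_f\one_G)|+C\Delta .
\]

We bound the maximum by continuing the chain to coarser scales. By Bronshtein's theorem \cite{Bro}, the convex functions on $[-1,1]^d$ that are bounded by $1$ and $1$-Lipschitz have $\epsilon$-entropy at most $C_d\epsilon^{-d/2}$ in the supremum norm. On $[-R,R]^d$ the functions $\Phi_f$, $f\in\B_\delta$, are convex, bounded by $C\ell$ and $C\sqrt\ell$-Lipschitz. So for $0\le j\le J$, where $2^J\asymp\ell$, the set $\B_\delta$ contains a $2^j$-net of log-cardinality at most $C(\ell/2^j)^{d/2}$. We may take the last net to be $\{f_*\}$.

Since $\min\{u^2,|u|\}\le C\Psi(e^{-u})$, every $h=(u_f-u_{f'})\one_G$ with $f,f'\in\B_\delta$ has $P\min\{h^2,|h|\}\le C\delta^2$. If also $|h|\le b$ with $b\ge1$, then $\|h\|^2\le Cb\delta^2$. By Bernstein's inequality, the step from $\mathcal F_0$ to the $1$-net costs at most $C\Delta$, outside probability $2e^{-t}$. Outside probability $2e^{-t-(J-j)}$, the step from level $j$ to level $j+1$ costs at most
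\[
C\big(\delta\sqrt{r_j/n}+r_j/n\big),\qquad r_j=2^j\big((\ell/2^j)^{d/2}+t+J-j\big).
\]
The sum $\sum_j2^{j/2}(\ell/2^j)^{d/4}$ is at most $C\sqrt\ell$ if $d=1$, and at most $C\ell^{d/4}\log\ell$ if $d\ge2$. Hence $\sum_jr_j\le(\sum_j\sqrt{r_j})^2\le C(\ell^d+\ell t)$. So with probability at least $1-Ce^{-t}$,
\[
\sup_{f\in\B_\delta}|\nu_nu_f|\le\frac\eta4\delta^2+C\,\frac{\ell^d+\ell t}n .
\]

Apply this at each scale $\delta^2=2^i\ell^d/n\le2K_0$, $i\ge0$, with $t+i+C$ in place of $t$. The extra term satisfies $C\ell i/n\le\eta\delta^2/4+C'\ell/n$. Together with \eqref{eq:large}, this gives $|\nu_nu_f|\le\eta K(f)+C(\ell^d+\ell t)/n$ for all $f\in\M$, with probability at least $1-e^{-t}$. The theorem follows from \eqref{eq:basic}. \hfill$\square$

\appendix

\section{Proofs of technical lemmas}\label{app:lemmas}

\subsection{Proof of Lemma~\ref{lem:lip}}

Define $w_f(x)\ge0$ by $f(x)=(2\pi)^{-d/2}e^{-w_f(x)^2/2}$. Under the probability measure $\phi(x-\theta)\mu(\de\theta)/f(x)$, the mean of $\theta-x$ is $\nabla\log f(x)$, and the mean of $e^{|\theta-x|^2/2}$ is $e^{w_f(x)^2/2}$. Jensen's inequality gives $|\nabla\log f|\le w_f$. This says that $|\nabla(w_f^2)|\le2w_f$, so $w_f$ is $1$-Lipschitz. The first two assertions follow.

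For the third, $w(f)\le\|w_f\|+(P|x|^2)^{1/2}$ and $\|w_f\|^2=2K(f)+\|w_{f_*}\|^2$. Also $\|w_{f_*}\|\le w(f_*)+(P|x|^2)^{1/2}$, and $w(f_*)^2\le\int|\theta|^2\,\de\mu_*\le C$ by Jensen's inequality. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:chi}}

Write $u=u_f=\Phi_{f_*}-\Phi_f$. We have $\Phi_f(0)\ge-w_0^2/2$ and $|\nabla\Phi_f(0)|\le w_0$. By convexity, $\Phi_f(x)\ge-w_0^2/2-w_0|x|$ and $x\cdot\nabla\Phi_f(x)\ge-w_0|x|$. Let $v(x)=x/(1+|x|^2)$. By \eqref{eq:Phi},
\[
u(x)\le C(1+|x|)^q,\qquad v(x)\cdot\nabla u(x)\le a(x):=C(1+|x|)^{q-2}.
\]
The function
\[
b=-\frac{\mathrm{div}(vf_*)}{f_*}=-\mathrm{div}\,v+v\cdot(x-\nabla\Phi_{f_*})
\]
satisfies $|b(x)-1|\le C(1+|x|)^{q-2}$, again by \eqref{eq:Phi}.

Let $\chi=(e^u-e)_+$. This function is locally Lipschitz, with $\nabla\chi=(\chi+e\one_{\{u>1\}})\nabla u$ almost everywhere. Since $e^uf_*$ has Gaussian decay and $|\nabla u|$ grows at most linearly, we may integrate by parts:
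\[
P[b\chi]=P[v\cdot\nabla\chi]\le P[a\chi]+C\,P(u>1).
\]
Since $q<2$, we have $b-a\ge1/2$ outside a fixed ball. Inside that ball $u\le C$, so $\chi\le C\one_{\{u>1\}}$. It follows that $P\chi\le C\,P(u>1)$, which is the first assertion.

For the second, $\Psi(e^{-u})\le e^{|u|}-1-|u|$ everywhere, and $e^{|u|}-1-|u|\le C(1-e^{-u/2})^2$ on $\{u\le1\}$. Moreover $P(1-e^{-u/2})^2=\He^2(f_*,f)$, and hence $P(u>1)\le C\He^2(f_*,f)$. Combine these facts with the first assertion. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:bulk}}

By \eqref{eq:R}, $P(S^c)\le CR^d\ell^{2d+2}\delta^2+n^{-2}\le\ell^{3d+2}\delta^2$.

Suppose that $|u_f(x)|>\tau/2$ for some $x\in S$. On the ball of radius $\tau/(16R)$ about $x$, the Lipschitz bounds give $|u_f|\ge\tau/4$ and $f_*\ge f_*(x)/2$. Then
\[
\delta^2\ge\He^2(f_*,f)\ge c\tau^2(\tau/R)^df_*(x)\ge c\,\ell^{d/2}\delta^2,
\]
which is false for large $n$. So $|u_f|\le\tau/2$ on $S$, and $|g_f|\le\tau$.

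For $|y|\le\tau$ we have $\Psi(1+y)=(\frac12+O(\tau))y^2$ and $(\sqrt{1+y}-1)^2=(\frac14+O(\tau))y^2$. For all $y>0$ we have $(\sqrt y-1)^2\le\Psi(y)$. These give the two displayed assertions, and the first of them gives $\|g_f\|\le2\delta$. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:rank}}

Fix $x_0\in I$ and $\theta_0\in J$, and let $y=(x-x_0)\cdot(\theta-\theta_0)$, so that $|y|\le a$. Then $\phi(x-\theta)=F_1(x)F_2(\theta)e^y$ for positive continuous functions $F_1,F_2$. Replace $e^y$ by its Taylor polynomial of degree $j-1$, where $j=\lceil e^2a\rceil$. The relative error is at most $e^aa^j/j!\le e^{a-j}\le e^{-a}$. Expanding the polynomial in monomials of $x-x_0$ gives at most $j^d$ terms of the required form. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:prune}}

We use the notation from the proof of Proposition~\ref{prop:dim}. Now $\delta=n^{-1/2+o(1)}$ and $\rho^2\sim2\ell$. Let $r^2=k\sqrt{\log\ell}$, so that $k=o(r^2)$ and $r^2=o(\ell)$. In particular, $B_{4r}\subset S$ and $2r\le\rho$.

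Write $\mu=\mu_0+\mu'+\mu''$, where $\mu'$ and $\mu''$ are the restrictions of $\mu$ to $\{\sqrt k\le|\theta|\le r\}$ and to $\{|\theta|>r\}$. Let $f'$ and $f''$ be the corresponding parts of $f$, and put
\[
p=\mu''(\R^d),\qquad\bar f=f_0+f'+pf_*\in\M .
\]
We need four estimates.
\begin{enumerate}[label=(\alph*)]
\item \emph{$p$ is negligible.} For $r<|\theta|\le\rho$ we have $\omega(\theta)\ge A_\theta(\theta)\ge ce^{r^2/4}$. By \eqref{eq:outer}, these atoms have negligible mass. The remaining mass satisfies $\mu(B_\rho^c)\le2\int_{B_\rho^c}f\le4P(S^c)+4\delta^2\lessapprox\delta^2$.

\item \emph{$[f']\lessapprox\delta$, and $[f']_{B_{4r}^c}$ is negligible.} For $|\theta|\le\rho/2$ we have $A_\theta(x)=\omega(\theta)e^{-|x-2\theta|^2/4}$ on all of $\R^d$. Apply Minkowski's inequality and \eqref{eq:outer}, noting that $|x-2\theta|\ge2r$ when $|x|>4r$ and $|\theta|\le r$.

\item \emph{$[f'']_{B_\rho}\lessapprox\delta$, and $[f'']_{B_r}$ is negligible.} This follows from \eqref{eq:bump} and \eqref{eq:outer}, since $|x_\theta|\ge2r$ when $|\theta|>r$.

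\item \emph{$[f_0-f_*]\lessapprox\delta$, and $[f_0-f_*]_{B_r^c}$ is negligible.} As in (b), $[f_1-f_0]\lessapprox\delta$, so the first claim follows from \eqref{eq:L2}. The polynomial $Q$ in \eqref{eq:inner} therefore has $\|Q\|_{L^2(\phi)}\lessapprox\delta$. Gaussian hypercontractivity \cite[Theorem 5.10]{Janson} gives $\|Q\|_{L^4(\phi)}\le3^{k'/2}\|Q\|_{L^2(\phi)}$. Hence $[\phi Q]_{B_r^c}\lessapprox3^{k'/2}\,\mathbb P(|Z|>r)^{1/4}\,\delta$, which is negligible because $k=o(r^2)$.
\end{enumerate}

Let $h=g_f-g_{\bar f}=\iota f''-p\one_S$. By (a) and \eqref{eq:W}, $\dist(h,W)$ is negligible. Since $f'$, $f''$ and $p$ are nonnegative,
\[
\langle g_{\bar f},h\rangle\ge-\int_S\frac{|f_0-f_*|\,f''}{f_*}-p\|g_{\bar f}\| .
\]
Split the integral at $|x|=r$ and apply Cauchy--Schwarz with (c) and (d). It is $\lessapprox e^{-m}\delta^2$. So is the last term, because $\|g_{\bar f}\|\lessapprox\delta$ by (a), (b) and (d). Therefore
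\[
\|g_f\|^2\ge\|g_{\bar f}\|^2+2\langle g_{\bar f},h\rangle\ge\|g_{\bar f}\|^2-\tau\delta^2 .
\]

Next, (a), (b), (d) and \eqref{eq:R} give
\begin{equation}\label{eq:edgeH}
\int_{S^c}\big(\bar f^{1/2}-f_*^{1/2}\big)^2\le\int_{B_R\setminus B_{4r}}\frac{(\bar f-f_*)^2}{f_*}+\mathbb P(|Z|>R-r)+2P(B_R^c)\le\tau^2\delta^2 .
\end{equation}
Thus $\He^2(f_*,\bar f)\le\|g_{\bar f}\|^2+\tau^2\delta^2\le CN/n$. Also $w(\bar f)\le C$, since $\bar f(0)\ge f(0)-p$. Lemma~\ref{lem:chi} gives $K(\bar f)\le CN/n\le\delta^2$, so $\bar f\in\B_\delta$.

Lemma~\ref{lem:bulk} now shows that $\{u_{\bar f}>1\}\subset S^c$. We have $\Psi(e^{-u})\le C(1-e^{-u/2})^2$ for $u\le1$, and $\Psi(e^{-u})\le e^u$ for $u>1$. By the first assertion of Lemma~\ref{lem:chi}, $\Ke(\bar f)$ is at most a constant times the left side of \eqref{eq:edgeH}. Hence $\Ke(\bar f)\le\tau\delta^2$. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:sub}}

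In case (A), constants may depend on $\mu_*$, $p$ and the cube. Let $k=\lfloor(1-\gamma)\kappa\ell/\log\ell\rfloor$. The polynomials $Q$ of degree at most $k$ with $\int Q\,\de\lambda=0$ form a space of dimension $D=\binom{k+d}d-1\sim(1-\gamma)^dN$. Write $|Q|_\infty$ for the maximum of $|Q|$ on the cube, and define
\[
TQ(x)=\frac p{f_*(x)}\int Q(\theta)\phi(x-\theta)\,\lambda(\de\theta).
\]
Then $P[TQ]=0$ and $|TQ|\le|Q|_\infty$. If $|Q|_\infty\le1$, then $f_*(1+TQ)$ is the mixture with mixing probability measure $\mu_*+pQ\lambda\le\mu_*+p\lambda$. It therefore suffices to prove that
\begin{equation}\label{eq:inj}
|Q|_\infty\le n^{(1-\gamma)/2+o(1)}\|TQ\|,
\end{equation}
and to let $(\psi_i)$ be an orthonormal basis of the range of $T$.

Let $\tilde Q(x)=\E Q(x+\mathrm iZ)$. Taylor expansion of $Q$ at $\theta$ writes $\tilde Q(\theta+\cdot)$ in the Hermite basis, with coefficients $\partial^{\mathbf j}Q(\theta)/\mathbf j!$ indexed by multi-indices $\mathbf j$. Hence
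\[
\E\tilde Q(\theta+Z)=Q(\theta),\qquad\E\tilde Q(\theta+Z)^2=\sum_{|\mathbf j|\le k}\frac{(\partial^{\mathbf j}Q(\theta))^2}{\mathbf j!}.
\]
A univariate polynomial of degree at most $k$ that is bounded by $1$ on $[-1,1]$ is bounded by $(2|y|+1)^k$ at $y\in\mathbb C$; this is Bernstein's classical growth estimate. Apply it in each variable. It shows that $|Q|\le C^k|Q|_\infty$ on the complex polydisc of radius $a$ about any $\theta$ in the support of $\mu_*$. Cauchy's estimate then gives $|\partial^{\mathbf j}Q(\theta)|\le\mathbf j!\,a^{-|\mathbf j|}C^k|Q|_\infty$.

In both cases $1\le k/a^2\le Ck^{1/\kappa}$ for large $n$. Since $\mathbf j!\le k^{|\mathbf j|}$,
\[
\|\tilde Q\|^2\le C^k(k/a^2)^k|Q|_\infty^2\le n^{1-\gamma+o(1)}|Q|_\infty^2 .
\]
Expansion in products of Legendre polynomials gives $|Q|_\infty^2\le(k+1)^{2d}\int Q^2\,\de\lambda$. Finally,
\[
p\int Q^2\,\de\lambda=\langle\tilde Q,TQ\rangle\le\|\tilde Q\|\,\|TQ\|,
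\]
and $p=n^{-o(1)}$. These three bounds give \eqref{eq:inj}. \hfill$\square$

\section{Proof of Theorem~\ref{thm:entropy}}\label{app:entropy}

As in \cite{GvdV,SG,GGMT}, we replace the mixing measure by a discrete one through moment matching. The saving comes from matching moments only for those pairs $(x,\theta)$ at which the atom $\theta$ has nearly its largest influence. These pairs form an almost monotone set, which we count through Minty's parametrization by $x+\theta$ \cite{Minty}. The function $s$ below is a sensitivity in the sense of Langberg and Schulman \cite{LS}. In this appendix constants depend only on $d$.

Let $b=C_1a$, with $C_1$ large, and let $R_1=3R+\sqrt{2b}$. Fix $f=f_\mu\in\M_R$. For $x\in B_R$ put
\[
p_x(\theta)=\frac{\phi(x-\theta)}{f(x)},\qquad s(\theta)=\max_{x\in B_R}p_x(\theta).
\]
By Lemma~\ref{lem:lip}, $p_x(\theta)\le e^{2R^2-|x-\theta|^2/2}$. This is at most $e^{-b}$ when $|\theta|>R_1$. From now on $\mu$ denotes its restriction to $B_{R_1}$, while $f$ is unchanged. Then $1-e^{-b}\le\int p_x\,\de\mu\le1$.

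For $\theta\in B_{R_1}$, the map $x\mapsto\log p_x(\theta)$ is $2R_1$-Lipschitz on $B_R$. So $s\le e^2\sum_xp_x$, where $x$ runs over a $1/R_1$-net of $B_R$. Hence
\begin{equation}\label{eq:sens}
\int s\,\de\mu\le e^2(3RR_1)^d .
\end{equation}

\paragraph{Active pairs.} Let
\[
\Gamma=\{(x,\theta)\in B_R\times B_{R_1}:p_x(\theta)\ge e^{-b}s(\theta)\}.
\]
For two points $(x,\theta)$ and $(x',\theta')$ of $\Gamma$,
\[
e^{(x-x')\cdot(\theta-\theta')}=\frac{p_x(\theta)\,p_{x'}(\theta')}{p_{x'}(\theta)\,p_x(\theta')}\ge e^{-2b}.
\]
Therefore
\begin{equation}\label{eq:minty}
|x-x'|^2+|\theta-\theta'|^2\le|(x+\theta)-(x'+\theta')|^2+4b .
\end{equation}
Tile $\R^d$ by half-open cubes of side $\sqrt b$. Call a pair of cubes $(I,J)$ \emph{active} if $I\times J$ meets $\Gamma$. By \eqref{eq:minty}, the points of $\Gamma$ for which $x+\theta$ lies in a given cube form a set of diameter at most $\sqrt{(d+4)b}$. Such a set meets at most $C$ products $I\times J$. Since $x+\theta\in B_{2R_1}$, there are at most $C(R_1/\sqrt b)^d$ active pairs.

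\paragraph{Moment matching.} Apply Lemma~\ref{lem:rank} to each active pair $(I,J)$, with $db$ in the role of $a$. Consider the resulting functions $\zeta_i\one_J$, together with $s$ and the constant $1$. The mean of an integrable random vector lies in the convex hull of its range. So by Carath\'eodory's theorem there is a positive measure $\lambda$ on $B_{R_1}$ that gives all these functions the same integrals as $\mu$ does, and has at most
\[
A=C(R_1/\sqrt b)^d\,b^d=CR_1^d\,b^{d/2}
\]
atoms.

Fix $x\in B_R$ and let $I$ be the cube that contains it. For every cube $J$,
\[
\Big|\int_Jp_x\,\de(\mu-\lambda)\Big|\le e^{-b}\int_Js\,\de(\mu+\lambda).
\]
If $(I,J)$ is active, this follows from Lemma~\ref{lem:rank} and the matched integrals. If not, it holds because $p_x\le e^{-b}s$ on $J\cap B_{R_1}$. Sum over $J$, and use \eqref{eq:sens} and $\int s\,\de\lambda=\int s\,\de\mu$. Since $e^{-b}=(\epsilon/R)^{C_1}$, for $C_1$ large we obtain
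\[
\sup_{B_R}|f_\lambda/f-1|\le e^{-b}\big(1+2e^2(3RR_1)^d\big)\le\epsilon/10 .
\]

\paragraph{Discretization.} Delete the atoms of $\lambda$ whose weight is below $e^{-2R^2}\epsilon/(10A)$. Since $p_x\le e^{2R^2}$, this changes $f_\lambda/f$ by at most $\epsilon/10$ on $B_R$. Round the remaining weights to integer powers of $e^{-\epsilon/10}$, and move each atom to a nearest point of a fixed $\epsilon/(20R_1)$-net of $B_{R_1}$. Each of these two operations changes $\log f_\lambda$ by at most $\epsilon/10$ on $B_R$. The logarithm of the resulting function is within $\epsilon$ of $\log f$ on $B_R$.

There are at most $e^{Ca}$ choices of weight and location for each of the at most $A$ atoms. So the functions obtained in this way form an $\epsilon$-net of log-cardinality at most $CAa\le C(R+\sqrt a)^da^{d/2+1}$. \hfill$\square$

\end{document}
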